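\documentclass[notitlepage]{scrartcl}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cb}{\bar\chi}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\whp}{\textbf{whp}}

\title{The Critical Window through Isoperimetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that expansion alone forces percolation on a regular graph to have the critical behaviour of $G(n,p)$. Let $G$ be any $d$-regular $n$-vertex graph whose normalised spectral gap $\gamma$ satisfies $\gamma=\omega(d^{-1/3})$. We prove that there is a $p_c=(1+o(1))/d$ such that, for $p=p_c(1+\lambda n^{-1/3})$, the orders of the components of $G_p$ divided by $n^{2/3}$ converge to Aldous's limit for $G(n,p)$. For $p=p_c(1+\epsilon)$ with $n^{-1/3}\ll\epsilon\ll\gamma$, there is typically a unique giant component, of order $(2+o(1))\epsilon n$.

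We assume no symmetry, no bound on the number of short cycles, and no relation between $d$ and $n$. In particular, the results hold for every regular expander whose degree tends to infinity, however slowly. We also show that the exponent $1/3$ in the hypothesis is best possible.
\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}
Given a graph $G$, the percolated subgraph $G_p$ keeps each edge independently with probability $p$. Let $L_1,L_2,\ldots$ be its components in decreasing order of size. For $G=K_n$, the phase transition discovered by Erd\H{o}s and R\'enyi \cite{ER60} is understood down to its finest scale, through the work of Bollob\'as \cite{B84}, \L{}uczak \cite{L90} and Aldous \cite{A97}. Let $B$ be a standard Brownian motion, and let $\mathbf Z(\lambda)$ be the decreasing sequence of lengths of the excursions of $B(u)+\lambda u-u^2/2$ above its running minimum.

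\begin{thm}[\cite{A97,B84,L90}]\label{th: ER}
Let $p=\frac{1+\epsilon}{n}$ with $\epsilon=o(1)$, and consider $G(n,p)$.
\begin{enumerate}[(a)]
\item If $\epsilon^3n\to-\infty$, then \whp\footnote{With high probability, that is, with probability tending to one.} $|L_1|=\Theta(\epsilon^{-2}\log(|\epsilon|^3n))$.
\item If $\epsilon n^{1/3}\to\lambda\in\mathbb R$, then $n^{-2/3}(|L_1|,|L_2|,\ldots)\to\mathbf Z(\lambda)$ in distribution in $\ell^2$.
\item If $\epsilon^3n\to\infty$, then \whp\ $|L_1|=(2+o(1))\epsilon n$ and $|L_2|=o(n^{2/3})$.
\end{enumerate}
\end{thm}

For \emph{fixed} $\epsilon$, the emergence of the giant is known to be a consequence of expansion. Frieze, Krivelevich and Martin \cite{FKM04} proved this for pseudo-random graphs. Diskin, Erde, Kang and Krivelevich \cite{DEKK} showed that, on a regular graph of growing degree, it suffices that the isoperimetric constant $i(G)=\min_{0<|A|\le n/2}e(A,A^C)/|A|$ tends to infinity. See \cite{DK} for the second-largest component, and \cite{CMW} for the critical probability of general finite graphs. The argument of \cite{DEKK} allows $\epsilon$ to decay only slowly with $d$, and that paper closes by asking what happens in the slightly supercritical regime.

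Results at the resolution of Theorem \ref{th: ER} have required more of the host. Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{BCHSS1,BCHSS2} treated vertex-transitive graphs satisfying a triangle condition, which they verified for the hypercube and for high-dimensional tori. Nachmias \cite{N09} treated transitive expanders of girth at least $(\frac23+c)\log_{d-1}n$. Van der Hofstad and Nachmias \cite{HN17} found the order of the slightly supercritical giant for the hypercube, and for transitive expanders of degree $\Omega(\log n)$ and girth $\Omega(\log_{d-1}n)$. The scaling limit for the hypercube is due to Blanc-Renaudie, Broutin and Nachmias \cite{BBN}. Without transitivity, the window is known when the host is a random regular graph \cite{NP10}, or converges to a suitable graphon \cite{BBBSW}. For a different model, the level sets of the free field, Goswami and Pal \cite{GP} derived mean-field critical behaviour from a spectral gap. This leaves the following question.

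\begin{question}\label{q: main}
Does expansion, with no further assumption, force a regular graph of growing degree to have the critical window of $G(n,p)$? If so, how much expansion is needed?
\end{question}

\subsection{Main results}
We answer both parts of Question \ref{q: main} in terms of the spectral gap. For a $d$-regular graph $G$, let $D$ be the adjacency matrix divided by $d$. Let $\lambda_2$ be the second-largest eigenvalue of $D$, and put $\gamma=\min\{\frac12,1-\lambda_2\}$.

\begin{theorem}\label{th: window}
Let $G$ be a $d$-regular $n$-vertex graph with $\gamma^3d\to\infty$. There exists $p_c=\frac{1+o(\gamma)}{d}$ such that, for every fixed $\lambda\in\mathbb R$ and $p=p_c(1+\lambda n^{-1/3})$, the components of $G_p$ satisfy
\[
n^{-2/3}(|L_1|,|L_2|,\ldots)\to\mathbf Z(\lambda)\qquad\text{in distribution in }\ell^2.
\]
\end{theorem}

The critical probability is defined in \eqref{e: tc} through the expected order of a component. Our second result describes both sides of the window.

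\begin{theorem}\label{th: giant}
Let $G$ and $p_c$ be as in Theorem \ref{th: window}. Let $\epsilon>0$ satisfy $\epsilon^3n\to\infty$ and $\epsilon=o(\gamma)$. Then \whp,
\begin{enumerate}[(a)]
\item if $p=p_c(1-\epsilon)$, then $|L_1|=\epsilon^{-2}(\epsilon^3n)^{o(1)}$; and,
\item if $p=p_c(1+\epsilon)$, then $|L_1|=(2+o(1))\epsilon n$ and $|L_2|=o(\epsilon n)$.
\end{enumerate}
\end{theorem}

Cheeger's inequality gives $\gamma\ge\frac12(i(G)/d)^2$, so both theorems hold whenever $i(G)=\omega(d^{5/6})$. If $i(G)=\Omega(d)$ and $d\to\infty$, then Theorem \ref{th: giant} covers every $\epsilon=o(1)$ outside the window. This includes all the pseudo-random graphs of \cite{FKM04}. Since $n$ may be arbitrarily large in terms of $d$, the conclusions also hold to any prescribed accuracy for expanders of sufficiently large constant degree. The hypercube, whose gap is $2/d$, is not covered.

The exponent in the hypothesis cannot be improved.

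\begin{theorem}\label{th: construction}
Let $d\to\infty$, let $0<\gamma_0=o(d^{-1/3})$, and let $N=N(d)$ be any positive integer. There are $d$-regular graphs on $n=(2+o(1))Nd$ vertices with $\gamma\ge\gamma_0$ for which the convergence in Theorem \ref{th: window} fails for every $p_c=(1+O(d^{-1/3}))/d$. If $N$ is bounded, it fails for every choice of $p_c$.
\end{theorem}

Our substitute for symmetry is the following observation. Many functions of a vertex $v$, such as the expected order of its component, satisfy $g\le f+pd\cdot Dg$ with $f$ small. When $pd\le1+o(\gamma)$, the spectral gap forces any such non-negative function to be nearly constant in every $L^q$ norm. This gives an averaged triangle condition without the lace expansion. We then identify the subcritical component law from near-equality in the Cram\'er--Rao inequality, and cross the critical point by analytic continuation.

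Section \ref{s: prel} collects our tools. Section \ref{s: two point} studies the two-point function and defines $p_c$, and Section \ref{s: typical} treats the component of a typical vertex. Theorems \ref{th: window}, \ref{th: giant} and \ref{th: construction} are completed in Sections \ref{s: window}, \ref{s: giant} and \ref{s: construction}. Section \ref{s: discussion} lists some open questions.

\section{Preliminaries}\label{s: prel}
Until Section \ref{s: construction} we assume that $\sigma:=1/(\gamma^3d)\to0$. Note that $n^{-1/3}\le d^{-1/3}=\sigma^{1/3}\gamma$. Implicit constants may depend on parameters declared fixed, and we ignore rounding.

For $f,g\colon V\to\mathbb R$ we use \emph{normalised} averages:
\[
\bar f=\tfrac1n\textstyle\sum_vf(v),\qquad \ip fg=\overline{fg},\qquad \|f\|_q^q=\overline{|f|^q}.
\]
We also write $f(A)=\sum_{v\in A}f(v)$ and $\Delta(A,B)=e(A,B)/d$. Inequalities between matrices are entrywise.

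Give each edge an independent Poisson clock of rate $1/d$, and let $G(t)$ consist of the edges which have rung by time $t$. Then $G(t)\sim G_p$ with $p=p(t)=1-e^{-t/d}$. Let $C_v$ be the component of $v$, and let $o$ be a uniformly random vertex. Let $T^U_t(u,v)$ be the probability that $u$ and $v$ are connected in $G(t)-U$, taken to be zero if either lies in $U$. Put $T_t=T_t^\emptyset$ and $\chi_t=T_t1$, so that $\chi_t(v)=\E|C_v|$ and $\cb_t=\E|C_o|$. Finally, let
\[
H_t(u,v)=T_t(u,v)\cdot(T_tDT_t)(u,v).
\]
We drop $t$ when it is clear. We use the Harris and BK inequalities freely (see \cite{G99}). The next lemma is standard, and goes back in essence to Aizenman and Newman \cite{AN84}.

\begin{lemma}\label{l: basic}
Let $f,f'\ge0$, and put $g=T^Uf$ and $g'=T^Uf'$.
\begin{enumerate}[(a)]
\item $g\le f+tDg$.
\item $T^{U\cup A}f\ge g-T(1_Ag)$ for every $A\subseteq V$.
\item (Tree-graph inequality.) The probability that $u,v,w$ lie in one component of $G(t)-U$ is at most $\sum_zT^U(z,u)T^U(z,v)T^U(z,w)$. For more vertices, the analogous bound holds with a sum over binary trees.
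\item $\ip g{Dg'}-\ip g{Hg'}\le\frac{d}{dt}\ip f{T^Uf'}\le\ip g{Dg'}$.
\item Let $P$ be the matrix of connection probabilities of a finite random graph with independent edges. Let $P^+$ be this matrix after each pair $uv$ is added independently with probability at most $M(u,v)$. Then $P^+\le P+PMP^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), consider the first edge of an open path, and use $pd\le t$. For (b), split a path at a vertex of $A$ and apply BK. Part (c) is proved in \cite{AN84}. For (e), condition on the original component of one endpoint, and consider the last exit of a path from it.

For (d), Russo's formula shows that the derivative is
\[
\frac1n\E\sum_{A\ne B}f(A)\Delta(A,B)f'(B)=\frac1n\E\sum_Af(A)\sum_{u\in A}(DT^{U\cup A}f')(u),
\]
where $A,B$ run over the components of $G(t)-U$. This is at most $\ip g{Dg'}$. By (b), the deficit is at most $\frac1n\sum_{y,u,w}f(y)\Pp[y,u,w\text{ are connected off }U](DT)(u,w)g'(w)$. By (c), this is at most $\ip g{Hg'}$.
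\end{proof}

Let $Q(\Gamma)$ be the sum of the squares of the component orders of a graph $\Gamma$. If $\Gamma$ has vertex weights, the order of a component means its total weight. The next lemma is a version of Hutchcroft's universal tightness theorem \cite{H21}.

\begin{lemma}\label{l: tight}
Let $\Gamma$ be a random graph with independent edges and positive integer vertex weights. If $\Pp[Q(\Gamma)\ge u]\le\frac12$, then $\E Q(\Gamma)=O(u)$.
\end{lemma}
\begin{proof}
Replacing each vertex by a path whose edges are present with probability one, we may assume all weights are $1$. Every tree has two edge-disjoint subtrees, each containing at least a third of its vertices. Hence BK gives $\Pp[Q\ge9y]\le\Pp[Q\ge y]^2$ for all $y$, and so $\Pp[Q\ge9^ju]\le2^{-2^j}$.
\end{proof}

\begin{lemma}\label{l: marks}
In a random graph with independent edges, let the vertices receive red marks and blue marks, all independently. Let $Y$ count the components carrying both colours. Then $\Pp[Y=0]\le e^{-\E Y}$.
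\end{lemma}
\begin{proof}
Order the vertices $v_1,v_2,\ldots$. Let $E_i$ be the event that $C_{v_i}$ carries both colours, and let $K_i=\bigcup_{j<i}C_{v_j}$. Let $\phi_i(K)$ be the probability that $v_i\notin K$ and that its component off $K$ carries both colours. Then $\E Y=\sum_i\E\phi_i(K_i)$. Both $\phi_i(K_i)$ and the event $F_i=\bigcap_{j<i}E_j^C$ are decreasing. By the Harris inequality, $\Pp[E_i\mid F_i]=\E[\phi_i(K_i)\mid F_i]\ge\E\phi_i(K_i)$. Now multiply the probabilities $\Pp[E_i^C\mid F_i]$.
\end{proof}

\begin{lemma}[{\cite[Proposition 4 and Lemma 17]{A97}}]\label{l: aldous}\leavevmode
\begin{enumerate}[(a)]
\item Given finitely many positive weights $y_i$ and $q>0$, join each pair $ij$ independently with probability $1-e^{-qy_iy_j}$. Put $\Sigma_r=\sum_iy_i^r$. If $\Sigma_3/\Sigma_2^3\to1$, $q-1/\Sigma_2\to\lambda$ and $\max_iy_i/\Sigma_2\to0$, then the ordered component weights converge in distribution in $\ell^2$ to $\mathbf Z(\lambda)$.
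\item If $\Gamma'$ is a subgraph of a weighted graph $\Gamma$, then the squared $\ell^2$ distance between their ordered component weights is at most $Q(\Gamma)-Q(\Gamma')$.
\end{enumerate}
\end{lemma}

\subsection{The Breadth First Search algorithm}\label{s: BFS}
Explore $C_o$ by Breadth First Search, querying only edges to undiscovered vertices. Stop when $k$ vertices have been found or the component is exhausted; we allow $k=\infty$. Put $N_v=\min\{|C_v|,k\}$. A transcript with $a$ positive and $b$ negative answers has probability $p^a(1-p)^b/n$, where $a\le k$ and $a+b\le dN_o$.

Let $\Xi$ be the derivative in $t$ of the logarithm of this probability. For any function $\Phi$ of the transcript, $\frac d{dt}\E\Phi=\E[\Xi\Phi]$. Moreover, $\Xi$ is a sum of martingale differences, one per query, each of conditional variance $d^{-2}(e^{t/d}-1)^{-1}\le1/(td)$. Together with Cauchy--Schwarz, this gives, for $t\ge\frac12$,
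\begin{equation}\label{e: score}
\E\Xi^2\le\frac{\E N_o}{t},\qquad\Big|\frac d{dt}\E N_o\Big|\le\sqrt{2k}\,\E N_o .
\end{equation}
The formula for the probability of a transcript makes $\E_t\Phi$ an entire function of $t$. We have $|1-p(t+iu)|=1-p(t)$ and $|p(t+iu)|^2\le p(t)^2(1+u^2/t^2)$. Hence, if $0\le\Phi\le N_o$ and $t\ge\frac12$, then
\begin{equation}\label{e: complex}
|\E_{t+iu}\Phi|\le e^{2ku^2}\,\E_tN_o .
\end{equation}

\section{The two-point function}\label{s: two point}
Throughout this section, $\xi$ is any sequence with $\sigma^{1/10}\le\xi=o(1)$, and $\hat t=1+3\xi\gamma$. We begin with the lemma which replaces transitivity.

\begin{lemma}\label{l: flat}
Fix $q\in\{2,4,8,\ldots\}$. If $f,g\ge0$ and $g\le f+\hat tDg$, then
\[
\|g\|_q\le(1+O(\xi))\max\Big\{\bar g,\frac{\|f\|_q}{\xi\gamma}\Big\}.
\]
In particular, if $\|f\|_8\le\xi\gamma\bar g$, then $\|g-\bar g\|_4=O(\xi^{1/6})\bar g$.
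\end{lemma}
\begin{proof}
For $a,b\ge0$ we have the Stroock--Varopoulos inequality $(a^{q-1}-b^{q-1})(a-b)\ge\frac2q(a^{q/2}-b^{q/2})^2$. Summing over edges and using the spectral gap,
\[
\ip{g^{q-1}}{(I-D)g}\ge\tfrac2q\ip{g^{q/2}}{(I-D)g^{q/2}}\ge\tfrac{2\gamma}q\big(\|g\|_q^q-\|g\|_{q/2}^q\big).
\]
We may assume that $\|f\|_q\le\xi\gamma\|g\|_q$. Since $(I-D)g\le f+3\xi\gamma Dg$, H\"older's inequality bounds the left-hand side by $4\xi\gamma\|g\|_q^q$. Thus $\|g\|_q\le(1+O(\xi))\|g\|_{q/2}$, and the first claim follows by induction. For the second, interpolate between $\|g-\bar g\|_2^2=O(\xi)\bar g^2$ and $\|g-\bar g\|_8=O(\bar g)$.
\end{proof}

Call $t$ \emph{admissible} if $t\le\hat t$ and $\cb_t\ge1/(\xi\gamma)$. By Lemma \ref{l: basic}(a), we may apply Lemma \ref{l: flat} to $\chi$, and then to $Tf$, whose mean is $\ip\chi f$. At admissible times this gives
\begin{equation}\label{e: flat}
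\|\chi\|_q=(1+O(\xi))\cb,\qquad\|\chi-\cb\|_4=O(\xi^{1/6})\cb,\qquad\|Tf\|_q=O(\cb)\|f\|_q .
\end{equation}
The tree-graph and H\"older inequalities then give, for fixed $j$,
\begin{equation}\label{e: moments}
\E|C_o|^2\le\|\chi\|_3^3=(1+O(\xi))\cb^3,\qquad\E|C_o|^j=O(\cb^{2j-1}).
\end{equation}

\begin{lemma}\label{l: walk}
For all $j\ge1$ and $u,v\in V$, we have $D^j(u,v)\le2/n+O((1-\gamma)^j/d)$.
\end{lemma}
\begin{proof}
For $j\le3$ use $D^j(u,v)\le1/d$. Let $\mu$ be the spectral measure of $D$ at $v$, so that $\int y^2d\mu=1/d$ and $\mu(\{1\})=1/n$. For $i\ge1$, the inequality $D^{2i+1}(v,v)\ge0$ gives $\int_{y<0}|y|^{2i+1}d\mu\le\int_{y>0}y^{2i+1}d\mu$. Hence
\[
D^{2i+2}(v,v)\le2\int_{y>0}y^{2i+1}d\mu\le\frac2n+\frac{2(1-\gamma)^{2i-1}}d.
\]
Cauchy--Schwarz extends this to off-diagonal entries. Multiplying by $D$ does not increase the largest entry, which covers odd $j$.
\end{proof}

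We next split $T$ into a short-range part and a nearly constant part. A split at the mixing time also appears in \cite{HN17}. Their argument requires $p(d-1)$ raised to the mixing time to be close to $1$, which we do not assume.

\begin{lemma}\label{l: triangle}
Let $t$ be admissible with $\cb\le n^{1/3}$. There are symmetric matrices $S,F\ge0$ with $F\le T\le S+F$, and a number $L=O(\sigma^{1/5}n^{1/3})$, such that the following hold with $X=\max\{\chi,L\}$.
\begin{enumerate}[(a)]
\item $\sum_uF(u,v)^2\le(1+O(\xi))X(v)^2/n$ for every $v$.
\item Take a product, in any order, of one or two copies of $D$ and three matrices from $\{S,F\}$, at least one of which is $S$. Its diagonal entries are $O(\sigma^{1/5})$.
\item $(TD^2T)(v,v)=O(\sigma\gamma+X(v)^2/n)$ for every $v$.
\item $\ip g{Hg'}=O(\sigma^{1/5}+\cb^3/n)\|g\|_4\|g'\|_4$ for all $g,g'\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
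Put $\nu=n/d$ and $J=\lceil\gamma^{-1}\log\nu\rceil+1$. For a large constant $C$, define
\[
S=\sum_{j<J}(\hat tD)^j,\qquad F=\max\{T-S,0\},\qquad L=\frac{C\nu^{1/100}}{\xi\gamma}.
\]
We have $\hat t^J=O(\nu^{3\xi})$. Thus the row sums of $S$ are at most $L$, and by Lemma \ref{l: walk} the entries of $(\hat tD)^J$ are $O(\nu^{3\xi}/n)$. Since $1/\gamma=\sigma^{1/3}d^{1/3}$, we also have $\nu^{1/100}L=O(\sigma^{1/5}n^{1/3})$.

(a) From $T\le I+\hat tDT$ and $S=I+\hat tDS-(\hat tD)^J$ we get $F\le(\hat tD)^J+\hat tDF$. Apply Lemma \ref{l: flat} to the column $F(\cdot,v)$, whose mean is at most $\chi(v)/n$.

(b) If all three factors are $S$, then Lemma \ref{l: walk} bounds the diagonal by
\[
O\Big(\frac1d\sum_{j\ge0}(j+1)^2(\hat t(1-\gamma))^j+\frac{L^3}n\Big)=O(\sigma+L^3/n).
\]
Otherwise, iterate $T\le I+\hat tDT$ to get $T\le S+(\hat tD)^JT$. This gives $\max\chi=O(\nu^{3\xi}n^{1/3})$, and then shows that the entries of $F$ are $O(\nu^{6\xi}n^{-2/3})$. Bound one factor $F$ by its largest entry, and the other factors by their largest row sums. The result is $O(\nu^{9\xi}Ln^{-1/3})=O(\sigma^{1/5})$.

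(c) The quantity equals $\sum_u(DT)(u,v)^2\le2(SD^2S)(v,v)+2\sum_uF(u,v)^2$. As in (b), the first term is $O(1/(d\gamma^2)+L^2/n)$. The second is bounded by (a).

(d) Replace each $T$ in $H$ by $S+F$, and expand into eight matrices. For the seven which involve $S$, all row and column sums are diagonal entries covered by (b). These matrices therefore have operator norm $O(\sigma^{1/5})$. For the eighth, (a) gives $(FDF)(u,v)=O(X(u)X(v)/n)$. By \eqref{e: flat}, its contribution is
\[
O(1/n)\ip{gX}{T(g'X)}=O\big(\cb(\cb+L)^2/n\big)\|g\|_4\|g'\|_4.\qedhere
\]
\end{proof}

Let $t(x)$ be the time at which $\cb=x$. We define
\begin{equation}\label{e: tc}
\Lambda=\log(1/\sigma),\qquad x_0=n^{1/3}/\Lambda,\qquad t_c=t(x_0)+1/x_0,\qquad p_c=p(t_c).
\end{equation}

\begin{lemma}\label{l: ode}
There is an absolute constant $c_0>0$ such that the following hold.
\begin{enumerate}[(a)]
\item If $1/(\xi\gamma)\le x\le c_0n^{1/3}$, then $t(x)$ is admissible, and at that time $\frac d{dt}\cb=(1+O(\xi+x^3/n))x^2$.
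\item $|t_c-1|\le(2+o(1))\sigma^{1/10}\gamma$.
\item If $\gamma x\to\infty$ and $x\le c_0n^{1/3}$, then $t_c-t(x)=O(1/x)$. If moreover $x=o(n^{1/3})$, then $t_c-t(x)=(1+o(1))/x$.
\end{enumerate}
\end{lemma}
\begin{proof}
At admissible times $\ip\chi{D\chi}=(1+O(\xi))\cb^2$, by \eqref{e: flat}. So the formula in (a) follows from Lemmas \ref{l: basic}(d) and \ref{l: triangle}(d). Choose $c_0$ so that it implies $\frac d{dt}\cb\ge\cb^2/2$.

After $j$ vertices have been discovered, each of them has at least $d+1-j$ undiscovered neighbours. Hence $|C_v|$ stochastically dominates the order of the component of a vertex in $G(d+1,p)$. By Theorem \ref{th: ER}(b), $\cb_1=\Omega(d^{1/3})\gg1/(\xi\gamma)$. Also $\chi_t\le1/(1-t)$ for $t<1$. Thus $t(1/(\xi\gamma))\in[1-\xi\gamma,1]$.

From that time, $1/\cb$ decreases at rate at least $\frac12$ as long as $t\le\hat t$ and $\cb\le c_0n^{1/3}$. So $\cb$ reaches $c_0n^{1/3}$ by time $1+2\xi\gamma$. This proves (a). Taking $\xi=\sigma^{1/10}$ gives (b), because $1/x_0\le\Lambda\sigma^{1/3}\gamma$.

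For (c), integrate (a) between $x$ and $x_0$ with $\xi=\max\{\sigma^{1/10},1/(\gamma x)\}$. If $x\ge x_0$, then $\xi=\sigma^{1/10}$. In either case,
\[
t_c-t(x)=\frac1x+O\Big(\frac\xi x+\frac{\sigma^{1/10}}{x_0}+\frac{x^2+x_0^2}n\Big).
\]
Both $\sigma^{1/10}/x_0$ and $x_0^2/n$ are $o(n^{-1/3})$.
\end{proof}

In particular, $p_cd=1+o(\gamma)$. For $\epsilon=o(1)$, the probability $p_c(1+\epsilon)$ corresponds to the time $t_c+(1+o(1))\epsilon$. We may therefore work with times from now on.

\section{The component of a typical vertex}\label{s: typical}
The next lemma uses the Cram\'er--Rao inequality, which in percolation is due to Durrett and Nguyen \cite{DN85}. Here it is nearly an equality, so the order of a component nearly determines its score $\Xi$.

\begin{lemma}\label{l: CR}
Let $\gamma x\to\infty$ and $x=o(n^{1/3})$. At time $t(x)$, with $k=\infty$, we have $\E|C_o|^2=(1+o(1))x^3$ and $\E(\Xi-|C_o|/x)^2=o(x)$.
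\end{lemma}
\begin{proof}
We have $\E\Xi^2\le(1+o(1))x$ by \eqref{e: score}, and $\E|C_o|^2\le(1+o(1))x^3$ by \eqref{e: moments}. By Lemma \ref{l: ode}, $\E[\Xi|C_o|]=\frac d{dt}\cb=(1+o(1))x^2$. The first claim follows by Cauchy--Schwarz, and the second by expanding the square.
\end{proof}

For the rest of this section, let $\epsilon$ be as in Theorem \ref{th: giant}, and let $\xi=\max\{\sigma^{1/10},\sqrt{\epsilon/\gamma}\}$. Write $t=t_c+\tau\epsilon$. By Lemma \ref{l: ode}, $\cb=(1+o(1))/(|\tau|\epsilon)$ uniformly for $\tau$ in compact subsets of $(-\infty,0)$.

\begin{lemma}\label{l: law}
For fixed $\tau<0$, the measures $\epsilon\,\E[|C_o|;\epsilon^2|C_o|\in dy]$ converge weakly to $(2\pi y)^{-1/2}e^{-\tau^2y/2}dy$.
\end{lemma}
\begin{proof}
Let $\psi(\tau,a)=\epsilon\,\E[|C_o|e^{-a\epsilon^2|C_o|}]$ for $a\ge0$. By Lemma \ref{l: CR} and Cauchy--Schwarz,
\[
\partial_\tau\psi=\epsilon^2\,\E\big[\Xi|C_o|e^{-a\epsilon^2|C_o|}\big]=|\tau|\epsilon^3\,\E\big[|C_o|^2e^{-a\epsilon^2|C_o|}\big]+o(1)=\tau\,\partial_a\psi+o(1),
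\]
locally uniformly. So $\psi$ is asymptotically constant along the curves on which $a+\tau^2/2$ is constant. Therefore $\psi(\tau,a)=\psi(-\sqrt{\tau^2+2a},0)+o(1)\to(\tau^2+2a)^{-1/2}$. This is the Laplace transform of the stated limit.
\end{proof}

\begin{lemma}\label{l: mass}
Fix $K\ge1$, let $k=K\epsilon^{-2}$, and let $Z_k$ count the vertices in components of order at least $k$. For fixed $\tau\in[\frac12,1]$, \whp\ $Z_k=(2\tau+O(1/K))\epsilon n$, with an absolute implicit constant. For $\tau=-1$, \whp\ $Z_k>0$. Moreover, $\E N_o\le(2K+3)/\epsilon$ for $\tau\le1$.
\end{lemma}
\begin{proof}
We first find the mean of $N_o$. By Lemma \ref{l: law}, for $\tau<0$,
\[
\epsilon\,\E N_o\to f_K(\tau):=\frac1{\sqrt{2\pi}}\int_0^\infty\frac{\min\{y,K\}}{y^{3/2}}e^{-\tau^2y/2}\,dy\le\frac1{|\tau|}.
\]
Write $\min\{y,K\}e^{-\tau^2y/2}=K(e^{-\tau^2y/2}-1)+\big(K-(K-y)_+e^{-\tau^2y/2}\big)$. The first term contributes $-K|\tau|=K\tau$, and the second contributes an even entire function of $\tau$. So $f_K$ extends to an entire function with
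\[
f_K(\tau)=2K\tau+f_K(-\tau).
\]
By \eqref{e: score} and \eqref{e: complex}, the entire functions $\tau\mapsto\epsilon\,\E_{t_c+\tau\epsilon}N_o$ are eventually bounded on each compact subset of $\mathbb C$. By Vitali's theorem, they converge to $f_K$ everywhere. This gives the bound on $\E N_o$.

We turn to concentration. Let $R\to\infty$ slowly and let $r=R/\epsilon$. Let $N_v'$ be the minimum of $k$ and the number of vertices within distance $r$ of $v$ in $G(t)$. Then $N_o-N'_o$ is a function of the transcript, with values in $[0,N_o]$. By BK, the expected sum of the distances from $o$ to the vertices of $C_o$ is at most $\ip1{T^21}=\|\chi\|_2^2$. So for $\tau<0$ we have $\epsilon\,\E[N_o-N_o']\le\epsilon\|\chi\|_2^2/r\to0$. By Vitali's theorem again, the same limit holds for every $\tau$.

Let $|\tau|\le1$ and $t_0=t_c-\epsilon$. If $u$ and $v$ are at distance more than $2r$, then the events $\{N'_u\ge i\}$ and $\{N_v'\ge j\}$ can only both occur disjointly. Hence $\operatorname{Cov}(N_u',N_v')\le k^2\,\Pp[\operatorname{dist}(u,v)\le2r]$. Thinning $G(t)$ to $G(t_0)$ preserves a given path of length at most $2r$ with probability $e^{-O(R)}$. So $\Pp[\operatorname{dist}(u,v)\le2r]\le e^{O(R)}T_{t_0}(u,v)$, and
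\[
\operatorname{Var}\Big(\frac\epsilon n\sum_vN_v'\Big)\le\frac{\epsilon^2k^2e^{O(R)}\cb_{t_0}}{n}=\frac{e^{O(R)}}{\epsilon^3n}=o(1).
\]
Thus $\frac\epsilon n\sum_vN_v\to f_K(\tau)$ in probability. Finally,
\[
\sum_v\big(\min\{|C_v|,2k\}-\min\{|C_v|,k\}\big)\le kZ_k\le\sum_v\min\{|C_v|,k\}.
\]
So \whp\ $KZ_k/(\epsilon n)$ lies between $f_{2K}(\tau)-f_K(\tau)-o(1)$ and $f_K(\tau)+o(1)$. Both claims about $Z_k$ follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: giant}(a)]
Lemma \ref{l: mass} gives $|L_1|\ge\epsilon^{-2}$ \whp. For fixed $\eta>0$ and $m=\epsilon^{-2}(\epsilon^3n)^\eta$, \eqref{e: moments} gives $\Pp[|L_1|\ge m]\le n\E|C_o|^j/m^{j+1}=O((\epsilon^3n)^{1-\eta(j+1)})$. Take $j>1/\eta$.
\end{proof}

\section{The critical window}\label{s: window}
We stop the process just below the window and show that its components then merge almost as in the graph of Lemma \ref{l: aldous}(a). Comparing the two sets of merging rates in the Hilbert--Schmidt norm is the strategy used for the hypercube in \cite{BBN}.

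Let $\xi=\sigma^{1/10}$. Every positive power of $\sigma$ is smaller than every fixed negative power of $\Lambda$. Fix $\lambda$, and put
\[
x=x_0,\qquad t_0=t(x),\qquad t=t_c+(\lambda+o(1))n^{-1/3},\qquad s=t-t_0=(\Lambda+\lambda+o(1))n^{-1/3}.
\]
In this section $T$ and $\chi$ refer to time $t_0$. We call the components of $G(t_0)$ \emph{blocks}. A block is \emph{large} if its order is at least $k_0=n^{2/3}\Lambda^{-20}$, and \emph{small} otherwise. Let $\chi^\sm(v)=\E_{t_0}[|C_v|;|C_v|<k_0]$.

\begin{lemma}\label{l: apriori}
We have $\overline{\chi^\sm}=O(\Lambda^{-9}x)$ and $\cb_t=O(n^{1/3})$.
\end{lemma}
\begin{proof}
Let $k\in\{k_0,n^{2/3}\}$. At time $t(c_0\sqrt k)$ we have $\E N_o\le\sqrt k$. By Lemma \ref{l: ode}(c), this time is at least $t-O(k^{-1/2})$. So \eqref{e: score} gives $\E_tN_o=O(\sqrt k)$. The case $k=k_0$ is the first claim.

For $k=n^{2/3}$ we have $Q(G(t))\le\sum_vN_v+(\sum_vN_v/k)^2$, and $\E\sum_vN_v=O(n^{4/3})$. Markov's inequality and Lemma \ref{l: tight} give $n\cb_t=\E Q(G(t))=O(n^{4/3})$.
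\end{proof}

Let $a_i$ be the orders of the large blocks, and let $\Delta_{ij}$ be the value of $\Delta$ on blocks $i$ and $j$. Let $\Gamma$ be the graph on the large blocks, with weights $a_i$, in which two blocks are joined if an edge between them rings during $(t_0,t]$. Given $G(t_0)$, its edges are independent, with probabilities $1-e^{-s\Delta_{ij}}$.

\begin{lemma}\label{l: dust}
$\E[Q(G(t))-Q(\Gamma)]=o(n^{4/3})$.
\end{lemma}
\begin{proof}
Each ordered pair of vertices counted by the difference is connected by a self-avoiding path of blocks which contains a small block $C$. Condition on $C$ being a block. Each vertex of the pair either lies in $C$, or is connected off $C$ to an edge into $C$ which rings during $(t_0,t]$. These two connections are disjoint. By BK, the expected number of such pairs is at most $g(C)^2$, where $g=1+sD\chi_t$.

Using $g(C)^2\le|C|\sum_{v\in C}g(v)^2$ and summing over $C$, the expectation in the lemma is at most $n\ip{\chi^\sm}{g^2}$. The time $t$ is admissible, so Lemma \ref{l: apriori} and \eqref{e: flat} give $\bar g=O(\Lambda)$ and $\|g-\bar g\|_4=O(\Lambda\xi^{1/6})$. Therefore
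\[
\ip{\chi^\sm}{g^2}\le2\bar g^2\,\overline{\chi^\sm}+2\|\chi\|_2\|g-\bar g\|_4^2=o(n^{1/3}).\qedhere
\]
\end{proof}

For large blocks $i\ne j$ put $\cE_{ij}=s|\Delta_{ij}-a_ia_j/n|$, and put $\cE_{ii}=0$.

\begin{lemma}\label{l: HS}
$\E\sum_{i,j}\cE_{ij}^2=O(\Lambda^{-3})$.
\end{lemma}
\begin{proof}
Since $sx=O(1)$, it suffices to prove the following three bounds, with sums over $i\ne j$:
\[
\E\sum\frac{a_i^2a_j^2}{n^2}\le x^2,\qquad\E\sum\frac{\Delta_{ij}a_ia_j}n\ge(1-O(\Lambda^{-3}))x^2,\qquad\E\sum\Delta_{ij}^2\le(1+O(\Lambda^{-3}))x^2.
\]
The first is BK. If the second sum were taken over all pairs of blocks, its expectation would be $\frac d{dt}\cb=(1+O(\Lambda^{-3}))x^2$, by Lemma \ref{l: ode}(a). Pairs involving a small block contribute at most $2\ip{\chi^\sm}{D\chi}\le2x\overline{\chi^\sm}+2\|\chi\|_2\|\chi-x\|_2=O(\Lambda^{-9}x^2)$.

For the third, let $T^*(u,v)$ be the probability that $u$ and $v$ lie in the same large block. Then $T^*\le S+F$, and the tree-graph inequality gives $T^*(u,v)\le k_0^{-1}\sum_zT(u,z)T(v,z)\chi(z)$. By BK,
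\[
\E\sum\Delta_{ij}^2\le\tr(T^*DT^*D)\le\tr(FDFD)+2\tr(SDT^*D).
\]
By Lemma \ref{l: triangle}(a), the first trace on the right is at most $\sum_{u,v}F(u,v)^2\le(1+O(\xi))(\|\chi\|_2^2+L^2)$. By Lemma \ref{l: triangle}(b), the second is at most
\[
k_0^{-1}\sum_z\chi(z)(TDSDT)(z,z)=O(\sigma^{1/5}nx/k_0)=O(\sigma^{1/5}\Lambda^{21}x^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: window}]
Put $y_i=a_in^{-2/3}$ and $q=sn^{1/3}=\Lambda+\lambda+o(1)$. We first check the conditions of Lemma \ref{l: aldous}(a). For sums over all blocks, BK gives $\operatorname{Var}\sum_C|C|^r\le\E\sum_C|C|^{2r}$. We use this with \eqref{e: moments} and Lemma \ref{l: CR}, and discard the small blocks by Lemma \ref{l: apriori}. It follows that, in probability,
\[
\Sigma_2=\Lambda^{-1}+O(\Lambda^{-5/2}),\qquad\Sigma_3=(1+o(1))\Lambda^{-3},\qquad\max_iy_i^4\le\Sigma_4=O(\Lambda^{-5}).
\]
So the conditions hold in probability. By Lemma \ref{l: HS}, \whp\ $\cE$ has Hilbert--Schmidt norm, and hence operator norm, at most $\Lambda^{-7/5}$. Passing to subsequences, we may condition on $G(t_0)$ and treat all these facts as deterministic.

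Let $\Gamma'$ be the graph on the large blocks with edge probabilities $1-e^{-sa_ia_j/n}=1-e^{-qy_iy_j}$. Its component weights, divided by $n^{2/3}$, converge to $\mathbf Z(\lambda)$. So Lemma \ref{l: tight} gives $\E Q(\Gamma')=O(n^{4/3})$. Let $\Gamma^+$ use the larger of the two edge probabilities for each pair, coupled so as to contain $\Gamma$ and $\Gamma'$. Let $P,P',P^+$ be the three matrices of connection probabilities.

Considering the first and last edges of a path,
\[
P'_{ij}\le1_{i=j}+\frac{sa_ia_j}n\Big(1+\frac sn\,\E Q(\Gamma')\Big).
\]
Since $\frac sn\sum_ia_i^2\to1$, the operator norm of $P'$ is $O(\Lambda)$. By Lemma \ref{l: basic}(e), $P^+\le P'+P'\cE P^+$. As $\Lambda\cdot\Lambda^{-7/5}\to0$, the operator norm of $P^+$ is also $O(\Lambda)$.

The same lemma shows that $P^+-P$ and $P^+-P'$ are both at most $P^+\cE P^+$. Hence $\E[Q(\Gamma^+)-Q(\Gamma)]$ and $\E[Q(\Gamma^+)-Q(\Gamma')]$ are both
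\[
O\Big(\Lambda^2\cdot\Lambda^{-7/5}\sum_ia_i^2\Big)=O(\Lambda^{-2/5}n^{4/3}).
\]
By Lemmas \ref{l: aldous}(b) and \ref{l: dust}, the ordered component weights of $\Gamma'$, $\Gamma^+$, $\Gamma$ and $G(t)$ are \whp\ within $o(n^{2/3})$ of each other in $\ell^2$.
\end{proof}

\section{The giant component}\label{s: giant}
By Lemma \ref{l: mass}, about $2\epsilon n$ vertices lie in large components, and it remains to merge them. As in Ajtai, Koml\'os and Szemer\'edi \cite{AKS} and in \cite{DEKK}, we sprinkle and take a union bound over partitions. The difficulty is that the sets to be joined have density about $\epsilon$, so expansion does not supply short paths between them. We join them through subcritical components instead, whose spread is controlled by Lemma \ref{l: flat}.

Let $\epsilon$ and $\xi$ be as in Section \ref{s: typical}. Fix constants $\eta,\beta,\alpha,1/K$, each sufficiently small in terms of the previous ones. Constants $C_i,c_i$ below depend only on $\eta$ and $\beta$ unless stated otherwise. Put
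\[
t_0=t_c-\epsilon,\qquad t'=t_c+(1-\eta)\epsilon,\qquad t=t_c+\epsilon,\qquad k_0=\beta\epsilon^{-2},\qquad k=K\epsilon^{-2}.
\]
Blocks are again the components of $G(t_0)$, and are large if their order is at least $k_0$. Let $\cA$ be the union of the large blocks. Let $\cB$ be the union of the components of $G(t')$ of order at least $k$.

\begin{lemma}\label{l: AB}
With probability at least $1-\eta$, we have $|\cB\setminus\cA|\le\eta\epsilon n$.
\end{lemma}
\begin{proof}
Let $h(v)=\E_{t'}N_v$. Then $h\le1+t'Dh$ and $\bar h=\Theta(K/\epsilon)$, so Lemma \ref{l: flat} gives $\|h-\bar h\|_2=o(\bar h)$. Given that the block of $v$ is $C$, the expectation of $N_v$ at time $t'$ is at most $\sum_{u\in C}(1+2\epsilon Dh(u))$.

Define $\chi^\sm$ as before, with the present $t_0$ and $k_0$. By Lemma \ref{l: law}, $\overline{\chi^\sm}\le\sqrt\beta/\epsilon$. Hence
\[
\frac{\E|\cB\setminus\cA|}n\le\frac{\ip{\chi^\sm}{1+2\epsilon Dh}}k\le\frac{\overline{\chi^\sm}(1+2\epsilon\bar h)+2\epsilon\|\chi_{t_0}\|_2\|h-\bar h\|_2}k=O(\sqrt\beta\,\epsilon),
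\]
with an absolute constant. Now apply Markov's inequality.
\end{proof}

Let $x=\alpha/\epsilon$, $r_1=t(x)$ and $r_2=t(2x)$. Then $r_2<t_0$ and $r_2-r_1\ge1/(3x)$. Given a constant $C_1$ and a sequence $\zeta=o(1)$, call $U\subseteq V$ \emph{good} if
\begin{align*}
&\ip{D1_U}{\chi_{r_2}}\le C_1\alpha,&&\ip{D1_U}{T_{r_1}(1_U\chi_{r_1})}\le C_1\alpha^2,\\
&\ip{D1_U}{|\chi_{r_1}-x|}\le\zeta,&&\|D1_U\|_2^2\le\zeta^2\epsilon\gamma .
\end{align*}
Subsets of good sets are good.

\begin{lemma}\label{l: good}
For suitable $C_1$ and $\zeta$, the set $\cA$ is good with probability at least $1-\eta$.
\end{lemma}
\begin{proof}
Let $m=\chi_{t_0}/k_0$, so that $\|m\|_4=O(\epsilon/\beta)$. We have $\Pp[u\in\cA]\le m(u)$. By BK and the tree-graph inequality,
\[
\Pp[u,w\in\cA]\le m(u)m(w)+k_0^{-1}\sum_zT_{t_0}(u,z)T_{t_0}(w,z)\chi_{t_0}(z).
\]
By \eqref{e: flat}, the first and third quantities in the definition have expectations $O(\alpha/\beta)$ and $o(1)$. By Lemma \ref{l: triangle}(d), the expectation of the second is at most
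\[
\ip{Dm}{T_{r_1}(m\chi_{r_1})}+k_0^{-1}\ip{\chi_{t_0}}{H_{t_0}\chi_{r_1}}=O(\alpha^2/\beta^2)+o(1).
\]
By Lemma \ref{l: triangle}(c), the expectation of the fourth is at most
\[
\|m\|_2^2+O\Big(\frac\epsilon\beta\Big)\Big(\sigma\gamma+\frac{L^2+\epsilon^{-2}}n\Big)=o(\epsilon\gamma),
\]
since $L^2+\epsilon^{-2}=o(n^{2/3})$ and $n^{-1/3}\le\gamma$. Markov's inequality completes the proof.
\end{proof}

Let $A,B$ be disjoint sets of order at least $\eta\epsilon n$ such that $U=A\cup B$ is good. Put $f_A=\min\{D1_A,\zeta\gamma\}$, and define $f_B$ likewise. For $s>0$, mark each $v\notin U$ red with probability $1-e^{-sf_A(v)}$ and blue with probability $1-e^{-sf_B(v)}$, all independently. Let $\pi_s(A,B)$ be the conditional probability, given $G(r_2)-U$, that no component of this graph carries both colours.

\begin{lemma}\label{l: connect}
There are $c_1,c_2>0$ such that $\E\pi_s(A,B)\le\exp\{-c_2\epsilon^3n/\alpha^3\}$ for $s=c_1\epsilon/\alpha^2$.
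\end{lemma}
\begin{proof}
For $r\in[r_1,r_2]$, let $g_A=T_r^Uf_A$ and $g_B=T_r^Uf_B$. We have $\bar f_A\ge|A|/n-\|D1_U\|_2^2/(\zeta\gamma)\ge(\eta-\zeta)\epsilon$. By Lemma \ref{l: basic}(b) and goodness,
\[
C_1\alpha\ge\bar g_A\ge\ip{f_A}{\chi_{r_1}-T_{r_1}(1_U\chi_{r_1})}\ge(\eta-\zeta)\alpha-\zeta-C_1\alpha^2\ge\eta\alpha/2.
\]
Since $f_A\le\zeta\gamma$, Lemma \ref{l: flat}, applied with $\max\{\xi,\sqrt\zeta\}$ in place of $\xi$, gives $\|g_A-\bar g_A\|_4=o(1)$. The same holds for $B$. By Lemmas \ref{l: basic}(d) and \ref{l: triangle}(d),
\[
\frac d{dr}\ip{f_A}{T_r^Uf_B}\ge\bar g_A\bar g_B-o(1)\ge\eta^2\alpha^2/5.
\]
Integrating, $\ip{f_A}{T_{r_2}^Uf_B}\ge\eta^2\alpha\epsilon/15$.

Let $Y$ count the components of $G(r_2)-U$ which carry both colours. We use $(1-e^{-a})(1-e^{-b})\ge ab-\frac12(a^2b+ab^2)$ and the tree-graph inequality. With $g_A,g_B$ taken at time $r_2$,
\[
\frac{\E Y}n\ge s^2\ip{f_A}{T^U_{r_2}f_B}-\frac{s^3}2\,\overline{(g_A^2g_B+g_Ag_B^2)}\ge\frac{s^2\eta^2\alpha\epsilon}{15}-2s^3C_1^3\alpha^3.
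\]
For small $c_1$ this is at least $c_2\epsilon^3/\alpha^3$. Lemma \ref{l: marks} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: giant}(b)]
We first make Lemma \ref{l: connect} hold for all relevant pairs at once. Let $M$ be the number of large blocks. By BK, $\E\binom Mj\le(\E|\cA|/k_0)^j/j!$. So the expected number of pairs $(A,B)$ of disjoint unions of large blocks is
\[
\E3^M\le\exp\{2\E|\cA|/k_0\}=\exp\{O(\epsilon^3n/\beta^2)\}.
\]
The event that given sets $A,B$ form such a pair depends only on edges meeting $A\cup B$, so it is independent of $\pi_s(A,B)$. Since $\alpha$ is small, Lemma \ref{l: connect}, Markov's inequality and a union bound show the following. \textbf{Whp}, every such pair with $A\cup B$ good and $|A|,|B|\ge\eta\epsilon n$ satisfies
\[
\pi_s(A,B)\le\exp\{-c_2\epsilon^3n/(2\alpha^3)\}.
\]

The value $s$ exceeds the sprinkling available, so we reduce it. Let $\ell=2+\lceil2s/(\eta\epsilon)\rceil$, which is a constant. The marks with parameter $s$ are dominated by the union of $\ell$ independent sets of marks with parameter $\eta\epsilon/2$. A component which carries both colours does so already in the union of two of these sets. By the Harris inequality, $\pi_s\ge(\pi_{\eta\epsilon})^{\ell^2}$. Hence all the pairs above satisfy
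\begin{equation}\label{e: merge}
\pi_{\eta\epsilon}(A,B)\le\exp\{-c_3\epsilon^3n\},
\end{equation}
where $c_3>0$ depends on $\eta,\beta,\alpha$ but not on $K$.

Now condition on all clocks up to time $t'$. With probability at least $1-2\eta-o(1)$, the conclusions of Lemmas \ref{l: AB} and \ref{l: good} hold, \eqref{e: merge} holds, and $|\cB|=(2+O(\eta))\epsilon n$ by Lemma \ref{l: mass}. Assume all of this. Then $\cB$ consists of at most $3\epsilon^3n/K$ components.

Consider a partition of these components into two classes which meet $\cA$ in sets $A$ and $B$ of order at least $\eta\epsilon n$. Both $A$ and $B$ are unions of large blocks, and $A\cup B$ is good. For $v\notin A\cup B$, some edge from $v$ to $A$ rings during $(t',t]$ with probability $1-e^{-\eta\epsilon D1_A(v)}$, and similarly for $B$. These events are independent, and they dominate the marks with parameter $\eta\epsilon$. By \eqref{e: merge}, the probability that some such partition has no path between its classes in $G(t)$ is at most
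\[
2^{3\epsilon^3n/K}\exp\{-c_3\epsilon^3n\}=o(1).
\]
If there is no such partition, then one component of $G(t)$ contains all but $\eta\epsilon n$ vertices of $\cA\cap\cB$. Thus $|L_1|\ge(2-O(\eta))\epsilon n$.

On the other hand, Lemma \ref{l: mass} at time $t$ gives $|L_1|+|L_2|\le Z_k+2k\le(2+O(\eta))\epsilon n$ \whp. The implicit constants here are absolute and $\eta$ is arbitrary, so the theorem follows.
\end{proof}

\section{Tightness of Theorem \ref{th: window}}\label{s: construction}
As in the second construction of \cite{DEKK}, we add disjoint cliques to a sparser expander.

\begin{proof}[Proof of Theorem \ref{th: construction}]
For a large constant $C$, let $b=\lceil C\gamma_0d\rceil+2=o(d^{2/3})$, let $m=d-b+1$, and let $n=2Nm$. Take a $b$-regular bipartite graph on $n$ vertices with normalised spectral gap at least $1/C$, for instance a random one. Split each side into $N$ sets of order $m$, and turn each set into a clique. The resulting graph $G$ is $d$-regular. Adding edges increases the Laplacian, so $\gamma\ge b/(Cd)\ge\gamma_0$.

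Let $p\le(1+O(d^{-1/3}))/d$. The expected order $\chi_*$ of the component of a vertex in $G(m,p)$ is then $O(d^{1/3})$ (see \cite{BCHSS1}), so $pb\chi_*=o(1)$. Lemma \ref{l: basic}(e) gives $\max\chi\le\chi_*+pb\chi_*\max\chi$, and hence $\max\chi\le(1+o(1))\chi_*$. In particular, the expected number of connected pairs lying in different cliques is $o(nd^{1/3})$.

We may assume that $N\to\infty$ or that $N$ is bounded. If $N\to\infty$, then $\E|L_1|^2\le n\cb=o(n^{4/3})$ for all such $p$, and the convergence fails.

Let $N$ be bounded. By the bound on $\chi$ and Theorem \ref{th: ER} applied to the cliques, $|L_1|$ can be of order $n^{2/3}$ at $p_c$ only if $p_c=(1+O(d^{-1/3}))/d$. For such $p_c$ and large fixed $\lambda$, with probability at least $\frac12$ two given cliques each contain a connected set of order at least $n^{2/3}$. By our bound on connected pairs, \whp\ no component contains two such sets from different cliques. So $\Pp[|L_2|\ge n^{2/3}]\ge\frac12-o(1)$. However, by Theorem \ref{th: ER}, the second entry of $\mathbf Z(\lambda)$ tends to zero in probability as $\lambda\to\infty$.
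\end{proof}

\section{Discussion and avenues for future research}\label{s: discussion}
Theorems \ref{th: window} and \ref{th: construction} identify $d^{-1/3}$ as the order of the spectral gap above which every $d$-regular graph has the critical window of $G(n,p)$. In terms of the isoperimetric constant, a gap remains. We have shown that $i(G)=\omega(d^{5/6})$ suffices, while the graphs of Section \ref{s: construction} show that no bound of order $o(d^{2/3})$ does.

\begin{question}
What is the smallest exponent $a$ such that $i(G)=\omega(d^a)$ implies the conclusion of Theorem \ref{th: window}?
\end{question}

Outside the window, our bounds on the components other than the giant are weaker than those for $G(n,p)$. Lemma \ref{l: flat} allows a few vertices to have unusually large expected components, and these could matter when $n$ is very large in terms of $d$.

\begin{question}
Under which further assumption are the largest subcritical component and the second-largest supercritical component of order $\Theta(\epsilon^{-2}\log(\epsilon^3n))$?
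\end{question}

Finally, the hypercube has the limit of Theorem \ref{th: window} \cite{BBN}, although its gap is far below our threshold. It would be interesting to find a version of Lemma \ref{l: flat} which uses the better expansion of small sets, and so covers both kinds of host without symmetry.

\end{document}
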